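\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Left-orderability and coherent decompositions]{Left-orderable Dehn fillings and coherent handle decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Clay and Watson obstruct left-orderability of Dehn fillings by ruling out left-orderings of a knot group with a given peripheral slope. We give a condition on a Heegaard diagram, with no restriction on its genus, under which every left-ordering produces a taut foliation. For a knot exterior, a rational peripheral slope of the ordering is also a slope of the foliation. The obstruction then holds at every rational slope in the interior of the L-space interval. This applies to all tunnel number one knots and to all knots arising from almost alternating diagrams of the unknot. In the closed case, we show that left-orderability implies the existence of a taut foliation for irreducible double branched covers of almost alternating links, and for irreducible surgeries on alternating links satisfying a parity condition. Both families contain manifolds of arbitrarily large Heegaard genus.
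\end{abstract}

\maketitle

\section{Introduction}

We are concerned with deciding when a Dehn filling has left-orderable fundamental group, and with the orderings of the unfilled manifold that control the answer.

\begin{definition}
A left-ordering of a group $G$ is a total order for which $g>h$ implies $fg>fh$. A group is left-orderable if it is non-trivial and has a left-ordering.
\end{definition}

A \emph{knot manifold} is a compact, connected, oriented, irreducible 3-manifold $M$ whose boundary is an incompressible torus. We write $M(\alpha)$ for the filling along a rational slope $\alpha$. For a knot $K\subset S^3$ of genus $g(K)$, with meridian $\mu$ and longitude $\lambda$, the filling along $\mu^p\lambda^q$ is $S^3_{p/q}(K)$. Our starting point is the following criterion \cite{CW}.

\begin{theorem}[\bf Clay--Watson]
Let $K$ be a non-trivial knot, and let $p_i,q_i>0$ with $p_0/q_0<p_1/q_1$. Suppose that $\mu^{p_0}\lambda^{q_0}$ and $\mu^{p_1}\lambda^{q_1}$ have the same sign in every left-ordering of the knot group. Then $\pi_1(S^3_r(K))$ is not left-orderable for $p_0/q_0<r<p_1/q_1$.
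\end{theorem}

The proof shows that if $\pi_1(M(\alpha))$ is left-orderable, then $\pi_1(M)$ has a left-ordering in which $\langle\alpha\rangle$ is a convex subgroup of $\pi_1(\partial M)$. Following Boyer and Clay \cite{BC}, a rational slope admitting such an ordering is called \emph{weakly order-detected}. The criterion itself gives no means of checking its hypothesis, so one is left with:

\begin{question}\label{q:which}
Which slopes on a knot manifold fail to be weakly order-detected?
\end{question}

The usual approach is a calculation in a particular presentation. We replace that calculation with a foliation. Delete two curves from a Heegaard diagram of a closed manifold, or one curve from a diagram of a knot manifold, and consider the Heegaard Floer generators of what remains. Roughly, the diagram is \emph{coherent} if generators that differ by null-homotopic loops have the same sign. Definition \ref{def:coherent} gives the precise form.

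\begin{theorem}[\bf see Theorem \ref{thm:main} and Corollary \ref{cor:slopes}]
A closed, oriented, irreducible 3-manifold with a coherent decomposition and left-orderable fundamental group admits a co-oriented taut foliation. On a knot manifold with a coherent decomposition, every weakly order-detected rational slope is foliation-detected, and so does not lie in the interior of the set of L-space slopes.
\end{theorem}

For knots in $S^3$ this gives the following. The knots in case (2) are described in Section \ref{sub:aa}.

\begin{theorem}[\bf see Theorems \ref{thm:tunnel} and \ref{thm:D}]\label{thm:knots-intro}
Let $K$ be a non-trivial knot with a positive L-space surgery. Suppose that (1) $K$ has tunnel number one, or (2) $K$ arises from an almost alternating diagram of the unknot. Then no rational slope $r>2g(K)-1$ is weakly order-detected. In case (2), $\pi_1(S^3_r(K))$ is not left-orderable for any $r\ge 2g(K)-1$.
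\end{theorem}

The first conclusion is sharp, since $2g(K)-1$ is always order-detected \cite{BGH}. In the closed case we prove:

\begin{theorem}[\bf see Theorems \ref{thm:aa} and \ref{thm:links}]\label{thm:closed-intro}
Let $Y$ be a closed irreducible 3-manifold of one of the following kinds.
\begin{enumerate}
\item The double branched cover of a link obtained from a connected alternating diagram by replacing one crossing with a rational tangle.
\item Surgery on a non-split alternating link, where some homomorphism $\pi_1(Y)\to\bZ/2$ is non-trivial on every meridian.
\end{enumerate}
If $\pi_1(Y)$ is left-orderable, then $Y$ admits a co-oriented taut foliation. In particular, if $Y$ is an L-space then $\pi_1(Y)$ is not left-orderable.
\end{theorem}

\subsection{Background and further motivation}
An \emph{L-space} is a rational homology sphere $Y$ with $\operatorname{rk}\widehat{HF}(Y)=|H_1(Y;\bZ)|$. The L-space conjecture predicts, in part, that the fundamental group of an L-space is never left-orderable \cite{BGW}. We use three known facts.
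\begin{enumerate}
\item[(F1)] An L-space has no co-oriented taut foliation \cite{OSgenus,Bowden,KR}. Foliations here need only be continuous; see \cite{Calegari,CKR}.
\item[(F2)] A rational slope on a knot manifold is \emph{foliation-detected} if some co-oriented taut foliation meets the boundary transversely, in a foliation with no Reeb annuli and with a closed leaf of that slope. Such a slope lies in the closure of the set of slopes whose fillings are not L-spaces \cite{BGH}.
\item[(F3)] If a non-trivial knot $K$ has a positive L-space surgery, then $S^3_r(K)$ is an L-space exactly when $r\ge 2g(K)-1$ \cite{OSrational}.
\end{enumerate}

Clay and Watson applied their criterion to large surgeries on certain twisted torus knots. Nie reached the full range $r\ge2g(K)-1$ for $(1,1)$ L-space knots and for certain satellites \cite{Nie1,Nie2}. Clay and Lu extended the method to links \cite{CL}, and Nie treated surgeries on chainmail links \cite{Nie3}. Clay, Lu and Staruch recently showed, for many knots, that large slopes are not detected by orderings in which the peripheral subgroup is cofinal \cite{CLS}. The orderings that are not of this kind must then be excluded separately.

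The work closest to ours is that of Li \cite{Li}, which builds on a construction of S.~Rasmussen. Li shows that a closed irreducible manifold of Heegaard genus two with left-orderable group has a taut foliation. Hence L-space surgeries on tunnel number one knots are already known to have non-left-orderable groups. What is new in Theorem \ref{thm:knots-intro}(1) is the stronger statement about orderings of the knot group. In higher genus, the closest results concern double branched covers of alternating links \cite{BGW} and, more generally, the strong L-spaces of Levine and Lewallen \cite{LL}. Theorem \ref{thm:closed-intro}(1) passes from a single alternating link to all fillings of the double cover of an alternating tangle.

The idea of using an ordering to turn a Heegaard diagram into a branched surface is due to Rasmussen and Li; see also \cite{CD} for triangulations. Our additional ingredient is Lemma \ref{lem:heights}. It arranges any number of handles into one fundamental domain, whose translates are then stacked according to the ordering.

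Our results do not settle the case of a general L-space knot, since we do not know which knot exteriors are coherent. They also do not contain Li's theorem, because a genus two diagram of a closed manifold need not be coherent.

\subsection{Organization}
Section \ref{sec:criterion} states and proves the main criterion. Section \ref{sec:decomp} constructs coherent decompositions, and Section \ref{sec:examples} applies the criterion to them.

\section{A criterion for constructing taut foliations}\label{sec:criterion}

In this section $Y$ is a compact, connected, oriented, irreducible 3-manifold that is either closed or a knot manifold, and $G=\pi_1(Y)$. A \emph{decomposition} of $Y$ is an expression
\[Y=V\cup (X_1\cup\dots\cup X_n)\cup(R_1\cup\dots\cup R_n)\cup Z\]
of the following form. The piece $V$ is a solid torus, the $X_i$ are 1-handles attached to $V$, and the $R_j$ are 2-handles attached to the resulting handlebody. The remainder $Z$ is a non-empty disjoint union of solid tori and, when $\partial Y\neq\emptyset$, a collar of $\partial Y$. The \emph{cores} of the decomposition are the cores of $V$ and of the solid tori in $Z$.

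Orient the handles. A \emph{crossing} is an intersection point of the attaching circle of some $R_j$ with the belt circle of some $X_i$; it has a sign. A \emph{state} $\mathbf x$ is a set of $n$ crossings using each $X_i$ and each $R_j$ once. Its sign $\sgn(\mathbf x)$ is the product of the signs of its crossings and the sign of the permutation it defines. For each crossing, draw an edge through it joining the centres of the two handles. Given two states, the edges belonging to exactly one of them form disjoint loops in $Y$. The states are \emph{homotopic} if each of these loops is null-homotopic.

\begin{definition}\label{def:coherent}
A decomposition is coherent if it has at least one state, homotopic states have the same sign, and every core is non-trivial in $G$.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $Y$ has a coherent decomposition and that $>$ is a left-ordering of $G$. Then $Y$ admits a co-oriented taut foliation. If $\partial Y\ne\emptyset$, and $\alpha$ is a rational slope with $\langle\alpha\rangle$ convex in $(\pi_1(\partial Y),>)$, then $\alpha$ is foliation-detected.
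\end{theorem}

Two consequences will be used in the applications. The first follows at once from (F1).

\begin{corollary}\label{cor:closed}
An irreducible L-space with a coherent decomposition does not have left-orderable fundamental group.
\end{corollary}

\begin{corollary}\label{cor:slopes}
Let $M$ be a knot manifold with a coherent decomposition, and let $\alpha$ be a rational slope in the interior of the set of L-space slopes. Then $\alpha$ is not weakly order-detected, and $\pi_1(M(\alpha))$ is not left-orderable.
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and (F2). The second follows because a slope whose filling has left-orderable group is weakly order-detected \cite{CW}, \cite[Corollary 1.10]{BC}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
The proof has three stages. We assign heights in $G$ to the lifts of the handles, show that the lifts of height $1$ form a taut sutured manifold, and then foliate.

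The first stage rests on a version of complementary slackness for the transportation problem, with costs in a left-ordered group. It is in the spirit of Scarf's lemma \cite{Scarf}. For a real function $y$ on the edges of a directed graph, let $\partial y(v)$ be its sum over the edges leaving $v$ minus its sum over the edges entering $v$.

\begin{lemma}\label{lem:heights}
Let $G$ be a countable left-ordered group. Let $\Lambda$ be a finite connected directed graph with no directed cycles and with a chosen vertex $v_0$. Suppose each edge $e$, running from $e^-$ to $e^+$, has a label $g_e\in G$. Let $y^0$ be a strictly positive function on the edges, and suppose that $b=\partial y^0$ has non-zero sum over every non-empty proper set of vertices.

Then there are elements $h_v\in G$ with $h_{v_0}=1$, and a function $y\ge0$ with $\partial y=b$, such that
\[h_{e^-}\ge g_eh_{e^+}\quad\text{for every edge $e$, with equality whenever } y_e>0.\]
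The edges with $y_e>0$ form a connected spanning subgraph.
\end{lemma}

\begin{proof}
We first note two properties of an arbitrary $y\ge0$ with $\partial y=b$. Since there are no directed cycles, $y_e\le C$ for a constant $C$ depending only on $b$. By the hypothesis on $b$, there is a constant $c>0$, also independent of $y$, such that every cut contains an edge with $y_e\ge c$. Hence the edges with $y_e\ge c$ form a connected spanning subgraph.

Let $\rho$ be a dynamical realization of the ordering: an action of $G$ on $\bR$ by increasing homeomorphisms for which $g\mapsto\rho(g)(0)$ is strictly increasing. For $s\in[0,1]$ put $\rho_s(g)=(1-s)\rho(g)+s\cdot\mathrm{id}$. This is again an increasing homeomorphism. Fix $N\ge1$. For a real function $u$ on the vertices with $u_{v_0}=0$, set
\[\sigma^s_e(u)=u_{e^-}-\rho_s(g_e)(u_{e^+}),\qquad y^s_e(u)=\exp(-N\sigma^s_e(u)),\]
and let $F^s(u)=\partial y^s(u)-b$. The coordinates of $F^s(u)$ sum to zero. Discarding the coordinate at $v_0$, we may regard $F^s$ as a map from a Euclidean space to itself.

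Suppose that $F^s(u)=0$. Then $c\le y^s_e(u)\le C$ on a connected spanning subgraph, so $|\sigma^s_e(u)|$ is bounded on that subgraph. As $u_{v_0}=0$, this bounds $u$, independently of $s$ and $N$. The degree of $F^s$ on a large ball is therefore independent of $s$. Now $-F^1$ is the gradient of the function
\[u\mapsto\sum_e\Bigl(\tfrac1N\exp(-N\sigma^1_e(u))+y^0_e\,\sigma^1_e(u)\Bigr),\]
which is strictly convex and proper because $\Lambda$ is connected and $y^0>0$. So the degree is $\pm1$, and $F^0$ has a zero $u^N$.

Let $N\to\infty$ along a subsequence on which $u^N$ converges to some $u$, and the numbers $\exp(-N\sigma^0_e(u^N))$ converge to some $y_e$. Then $y\ge0$ and $\partial y=b$. Moreover $\sigma^0_e(u)\ge0$ for every $e$, with equality when $y_e>0$. The latter edges connect every vertex to $v_0$, so each $u_v$ lies in the orbit of $0$. Define $h_v$ by $u_v=\rho(h_v)(0)$.
\end{proof}

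Now fix a coherent decomposition of $Y$ and a left-ordering of $G$. The group $G$ is infinite and torsion-free. Thus the universal cover $\Yt$ is contractible, and it is irreducible by \cite{MSY}.

Cut $V$ and each solid torus of $Z$ along a meridian disc. Cut the collar, if there is one, along $\theta\times[0,1]$, where $\theta\subset\partial Y$ is a theta graph with hexagonal complement. Make these cuts in general position, with the disc in $V$ missing the feet of the $X_i$. Now $V$, the $X_i$, the $R_j$ and the components of $Z$ have all become balls, which we call \emph{pieces}.

The lifts of the pieces to $\Yt$ are called \emph{tiles}. They are embedded balls, because the cores have infinite order and $\partial Y$ is incompressible. By general position, the tiling is locally dual to a triangulation. In particular, tiles that meet share a face, and every union of tiles is a 3-manifold.

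Order the four types of piece as $V,X,R,Z$. Let $\Lambda$ have a vertex for each piece, and an edge for each $G$-orbit of faces between tiles of different types, directed from the earlier type to the later. This graph is connected and has no directed cycles. Its edges from type $X$ to type $R$ are exactly the crossings.

Choose a base tile $\tau_v$ for each piece $v$. Define $g_e$ by requiring that $\tau_{e^-}$ meet $g_e\tau_{e^+}$ along a face in the orbit $e$. If there is a collar, call it $v_0$, and choose $\tau_{v_0}$ to meet the boundary plane $\Pi$ stabilized by $P=\pi_1(\partial Y)$. Otherwise $v_0$ is arbitrary.

Call an edge \emph{tight} if equality holds for it in Lemma \ref{lem:heights}.

\begin{lemma}\label{lem:tight}
The $h_v$ can be chosen so that the tight edges form a connected spanning subgraph of $\Lambda$ that contains a state.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of some state. Let $\omega$ be a positive function on the edges with rationally independent values, and put $y^0=\chi+\varepsilon\omega$. For small $\varepsilon>0$, the sum of $b=\partial y^0$ over a non-empty proper set of vertices is an integer plus a small non-zero number. So Lemma \ref{lem:heights} applies.

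For each subgraph of $\Lambda$, the vectors $\partial y$ with $y\ge0$ supported on that subgraph form a closed cone. There are finitely many such cones. Taking $\varepsilon$ small enough, any of them that contains $b$ also contains $\partial\chi$. Hence there is $y'\ge0$, supported on tight edges, with $\partial y'=\partial\chi$.

No edge enters $V$, no edge leaves a piece of $Z$, and $\partial\chi$ vanishes at these vertices. So $y'$ is supported on crossings, and it has total $1$ at each $X_i$ and each $R_j$. By Birkhoff's theorem on doubly stochastic matrices, its support contains a state.
\end{proof}

Give the tile $g\tau_v$ the \emph{height} $gh_v\in G$. The inequalities of Lemma \ref{lem:heights} say:
\begin{itemize}
\item[$(*)$] if two tiles of different types meet, the one of earlier type is at least as high as the other.
\end{itemize}
Let $Q$ be the union of the tiles of height $1$. It contains exactly one lift of each piece, and $gQ$ is the union of the tiles of height $g$. An edge of $\Lambda$ is tight precisely when it lifts to a face between two tiles of $Q$. So $Q$ is a connected fundamental domain, by Lemma \ref{lem:tight}. Let $\partial_+Q$ and $\partial_-Q$ be the intersections of $Q$ with $\bigcup_{g>1}gQ$ and $\bigcup_{g<1}gQ$ respectively.

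We record how the heights behave on $V$ and $Z$. Along a lift of a core, the tiles have heights $ga^kh$, $k\in\bZ$, for some $g,h\in G$ and $a\neq1$. This sequence is strictly monotone.

The plane $\Pi$ is tiled by hexagons indexed by $p\in P$, and the hexagon $p$ lies in a tile of height $p$. The six neighbours of the hexagon $1$ come in inverse pairs, and each is the product of the two beside it. It follows that three consecutive neighbours are positive and the other three are negative. Write the positive ones as $p_1$, $p_1p_2$, $p_2$, so that $\{p_1,p_2\}$ is a basis of $P$.

\begin{proposition}\label{prop:homology}
$H_*(Q,\partial_+Q;\bQ)=0$.
\end{proposition}

\begin{proof}
Start with $\bigcup_{g>1}gQ$, and attach the tiles of $Q$ in the order $V,X,R,Z$. By $(*)$, when a tile is attached all of its neighbours of earlier type are present, and none of its neighbours of later type are.

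The tile of type $V$ is therefore attached along one of its two end discs. Each tile of type $X$ is attached as a 1-handle, and each tile of type $R$ as a 2-handle. A tile from a solid torus in $Z$ is attached along its lateral annulus together with one end disc. The tile from the collar is attached along its inner hexagon together with three consecutive sides. Thus the tiles of types $V$ and $Z$ are attached along discs, and they do not change the homotopy type.

By excision, $H_*(Q,\partial_+Q)$ is the homology of a complex $\bZ^n\to\bZ^n$. The $(i,j)$ entry of its matrix is the signed count of tight crossings between $X_i$ and $R_j$. The determinant is $\sum\sgn(\mathbf x)$, summed over the states all of whose crossings are tight. This sum is non-empty by Lemma \ref{lem:tight}. Any loop of tight edges lifts to a loop in $Q$, so all of these states are homotopic. By coherence they have the same sign, and the determinant is non-zero.
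\end{proof}

\begin{lemma}\label{lem:frontier}
Let $U\subset G$ be closed under passing to larger elements, and let $L_U$ be the frontier of $\bigcup_{g\in U}gQ$ in $\Yt$. Then $L_U$ has no closed components, and it meets each component of $\partial\Yt$ in a line or not at all.
\end{lemma}

\begin{proof}
A closed component would bound a compact region. This region is a union of translates of $Q$, so it contains a tile of type $V$. The lift of the core through that tile leaves the region in both directions, and so meets $L_U$ at least twice. This contradicts the monotonicity of the heights along it.

For the second claim we may translate and consider $\Pi$. The set $U\cap P$ is closed under multiplication by $p_1$ and $p_2$. Any two elements of $P$ can be carried to a common element by such multiplications. So the hexagons indexed by $U\cap P$ have connected union, and similarly for the remaining hexagons. If both sets are non-empty, they are unbounded, and their common frontier is a single line.
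\end{proof}

We next thicken the walls between the translates of $Q$. Take a dynamical realization of the ordering and blow up each point of the orbit of $0$ to an interval. This gives an action of $G$ on $\bR$ and a closed interval $I$ whose translates $gI$ are disjoint and ordered like $G$.

Let $B\subset\Yt$ be the set of points lying in at least two translates of $Q$. For $z\in B$, let $gQ$ and $g'Q$ be the lowest and highest translates containing $z$, and put $J(z)=[\max gI,\min g'I]$. Co-orienting each wall towards its higher side makes $B$ a branched surface, and
\[N=\{(z,t): z\in B,\ t\in J(z)\}\]
is its standard fibred neighbourhood. Indeed, along a line where translates with $g<g'<g''$ meet, the fibre for the wall $(g,g'')$ is the union of the fibres for $(g,g')$ and $(g',g'')$ and the interval $g'I$. This last interval lies in the vertical boundary. So we may identify $\Yt$, equivariantly, with the union of $N$ and disjoint copies of the $gQ$.

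The copy of $Q$ is a sutured manifold with $R_\pm(Q)=\partial_\pm Q$. Its sutures consist of the adjacent vertical boundary of $N$ together with the hexagon $Q\cap\partial\Yt$, if there is one. That hexagon has become a square, with two vertical sides and with its top and bottom on $R_\pm(Q)$.

The level sets of $t$ give a $G$-invariant foliation of $N$ transverse to the fibres. If $t$ is not interior to a translate of $I$, the level set is a copy of one of the surfaces $L_U$. The levels interior to $I$ have closure $S\times I$, where $S$ is the surface along which $\bigcup_{g>1}gQ$ meets $\bigcup_{g<1}gQ$. The union $W=Q\cup(S\times I)$ is the region between the level sets at $\min I$ and $\max I$. It is disjoint from its translates, and so it projects injectively to $Y$.

Only finitely many components of $S$ meet $Q$. Let $S_0$ be the union of those that are compact, and set $Q'=Q\cup(S_0\times I)$, with the evident sutured structure. By Lemma \ref{lem:frontier}, $S_0$ misses $\partial\Yt$.

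\begin{proposition}\label{prop:taut}
The sutured manifold $Q'$ is taut, it has at least one suture, and the surfaces $R_\pm(Q')$ are connected.
\end{proposition}

\begin{proof}
We have $H_*(Q',R_+(Q');\bQ)\cong H_*(Q,\partial_+Q;\bQ)=0$. By Lefschetz duality the same holds for $R_-(Q')$. As $Q'$ is connected, both surfaces are connected, and they have the same Euler characteristic.

If there were no sutures, $R_+(Q')$ would be a closed component of some $L_U$, contrary to Lemma \ref{lem:frontier}. Hence $\partial Q'$ is connected, and $Q'$ is a balanced sutured manifold. A compact submanifold of the irreducible, non-compact manifold $\Yt$ with connected boundary is irreducible, so $Q'$ is irreducible.

The sutured Floer homology of a balanced sutured manifold has Euler characteristic $\pm|H_1(Q',R_-(Q');\bZ)|$ whenever this group is finite \cite{FJR}. So it is non-zero here. But sutured Floer homology vanishes for an irreducible balanced sutured manifold that is not taut \cite[Proposition 9.18]{Juhasz}.
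\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the following theorem of Gabai \cite[Theorems 4.2 and 5.1]{Gabai}. A connected taut sutured manifold with non-empty annular sutures has a co-oriented foliation tangent to $R_\pm$ and transverse to the sutures. This foliation has no Reeb annuli on the sutures, and each leaf meets a closed transversal or a transverse arc from $R_-$ to $R_+$. Give $Q'$ such a foliation. We may assume that on the sutures it is transverse to the interval fibres.

Let $S_1$ be a component of $S$ that meets $Q$ and is not in $S_0$. Since $S_1$ is non-compact, it deformation retracts onto a graph containing the compact 1-manifold $S_1\cap Q$. The foliation already given on $(S_1\cap Q)\times I$ therefore extends to a foliation of $S_1\times I$ that is transverse to the fibres and tangent to $S_1\times\partial I$. On the remaining components of $S\times I$, keep the product foliation.

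We have now foliated $W$. Foliate its translates equivariantly, and keep the level sets of $t$ elsewhere. The translates of $I$ are disjoint, so only finitely many of those meeting a bounded set exceed any given length. The holonomy between nearby fibres is consequently continuous, and we obtain a $G$-invariant foliation of $\Yt$. It descends to a co-oriented foliation $\mathcal F$ of $Y$, transverse to $\partial Y$.

To see that $\mathcal F$ is taut, regard $Q'$ as a subset of $Y$. Its complement is filled by subarcs of the fibres of $N$. These are transverse arcs running from $R_+(Q')$ to $R_-(Q')$. A fibre in a suture of $Q'$ is a transverse arc from $R_-(Q')$ to $R_+(Q')$. The surfaces $R_\pm(Q')$ are connected and lie in leaves. So an arc of the first kind and any transverse arc from $R_-(Q')$ to $R_+(Q')$ can be joined, and perturbed to a closed transversal. Together with Gabai's theorem, this shows that every leaf meets a closed transversal.

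Finally, suppose that $\partial Y\ne\emptyset$, and consider the foliation induced on $\Pi$. By Lemma \ref{lem:frontier}, each level not interior to a translate of $I$ meets $\Pi$ in at most one line. The rest of $\Pi$ consists of strips between such lines, foliated transversely to their interval fibres. Every element of $P$ lies between two powers of $p_1p_2$. So the transversal running through the hexagons $(p_1p_2)^k$, $k\in\bZ$, meets every leaf in $\Pi$. It descends to a closed transversal in $\partial Y$ meeting every leaf, and thus there are no Reeb annuli.

If $\langle\alpha\rangle$ is convex in $P$, then it is bounded above in $P$. Hence $t_0=\sup\bigcup_k\alpha^kI$ is finite, and there are hexagons both above and below this level. The point $t_0$ is fixed by $\alpha$, so it lies in no translate of $I$. The line in $\Pi$ at level $t_0$ is invariant under $\alpha$, and it descends to a closed leaf of slope $\alpha$.
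\end{proof}

\subsection{A remark on cofinality}
Boyer and Clay prove that if some slope on a knot manifold $M$ is not weakly order-detected, then $\pi_1(\partial M)$ is cofinal in every left-ordering of $\pi_1(M)$ \cite{BC}. They conjecture that this situation occurs exactly when $M$ is \emph{Floer simple}, meaning that its L-space slopes form an interval with non-empty interior. Corollary \ref{cor:slopes} gives one direction for coherent manifolds.

\begin{corollary}
If a Floer simple knot manifold $M$ has a coherent decomposition, then $\pi_1(\partial M)$ is cofinal in every left-ordering of $\pi_1(M)$.
\end{corollary}

\section{Coherent decompositions and related constructions}\label{sec:decomp}

A decomposition gives generators $a,x_1,\dots,x_n$ for the fundamental group, where $a$ is the core of $V$. The attaching circle of $R_j$ reads a relator $r_j$. Occurrences of $x_i^{\pm1}$ in $r_j$ correspond to crossings of sign $\pm1$.

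\subsection{Definite decompositions}
Call a decomposition \emph{definite} if $Z$ is connected, there is at least one state, and all states have the same sign. This property survives Dehn filling, which simply enlarges the collar to a solid torus. The next proof adapts the sign argument of Levine and Lewallen \cite{LL}.

\begin{proposition}\label{prop:definite}
If $\pi_1(Y)$ is left-orderable, then any definite decomposition of $Y$ is coherent.
\end{proposition}

\begin{proof}
We need only show that the cores are non-trivial. Suppose that $a=1$, and fix a left-ordering. Orient the 1-handles so that every $x_i\ge1$. The set $J=\{i:x_i>1\}$ is non-empty. Fix a state $\mathbf x$. Number and orient the 2-handles so that $\mathbf x$ pairs $X_j$ with $R_j$ by a positive crossing. These changes preserve definiteness.

For $j\in J$, the word $r_j$ contains the letter $x_j$ and represents $1$. It must therefore contain $x_k^{-1}$ for some $k=k(j)\in J$. The function $j\mapsto k(j)$ has a cycle, of length $m\ge1$ say. On the $m$ corresponding 2-handles, replace the crossings of $\mathbf x$ by these negative crossings. The result is a state of sign $(-1)^{m-1}(-1)^m\sgn(\mathbf x)=-\sgn(\mathbf x)$, a contradiction.

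If $Z$ is a solid torus, turn the decomposition upside down. This gives a definite decomposition in which $Z$ plays the role of $V$, so its core is also non-trivial.
\end{proof}

\subsection{Decompositions of genus two}

\begin{proposition}\label{prop:genus2}
A knot manifold $M$ obtained by attaching one 2-handle to a genus two handlebody has a coherent decomposition.
\end{proposition}

\begin{proof}
Choose a pair of meridian discs for the handlebody meeting the attaching circle minimally. They give a decomposition with $n=1$ and a presentation $\langle a,x\mid r\rangle$. The word $r$ is cyclically reduced, since otherwise an isotopy or a wave move would reduce the number of intersections. Both letters occur in $r$, since a free product of two cyclic groups does not contain $\bZ^2$. In particular there is a state.

By Weinbaum's theorem \cite{Weinbaum}, no proper non-empty subword of a cyclically reduced relator is trivial in the corresponding one-relator group. Thus $a\ne1$. It also follows that $r$ lifts to a simple loop in the Cayley graph, so that a lift of the 2-handle runs over each lift of the 1-handle at most once. Hence distinct states are never homotopic.
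\end{proof}

\subsection{Decompositions from alternating diagrams}
Let $D$ be a connected alternating diagram of a link $L$, with at least one crossing, and mark two adjacent regions. A \emph{Kauffman state} chooses one corner at each crossing of $D$ so that every unmarked region is used once. Kauffman states correspond to spanning trees of a checkerboard graph \cite{Kauffman}. Because $D$ is alternating, their number is $\det(L)=|\Delta_L(-1)|=|H_1(\Sigma(L);\bZ)|$, where $\Sigma(L)$ is the double branched cover \cite{Crowell}.

Our first construction is the one underlying the Dehn presentation. The exterior of the projection of $L$ is a handlebody, made of two balls and a 1-handle for each region. Let $V$ consist of the two balls and the handles of the marked regions; its core is a meridian of $L$. At each crossing of $D$, attach a 2-handle separating the two strands. It runs once over each of the four corners. What remains is a tubular neighbourhood of $L$. Regluing its components gives a decomposition of any surgery on $L$, whose states are the Kauffman states.

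\begin{proposition}\label{prop:dehn}
Orient $L$. If two states of this decomposition have opposite signs, then one of the loops by which they differ has odd total linking number with $L$.
\end{proposition}

\begin{proof}
Pass to the infinite cyclic cover of the link exterior defined by total linking number. The preimage of $V$ is contractible, so the handles give a square presentation matrix for the Alexander module. Its determinant is
\[\Delta_L(t)\doteq\sum_{\mathbf x}\sgn(\mathbf x)\,t^{k(\mathbf x)}.\]
Here $k(\mathbf x)-k(\mathbf y)$ is the sum of the total linking numbers of the loops by which $\mathbf x$ and $\mathbf y$ differ, suitably oriented. The number of terms equals $|\Delta_L(-1)|$. So $\sgn(\mathbf x)(-1)^{k(\mathbf x)}$ does not depend on $\mathbf x$.
\end{proof}

The second construction is Greene's diagram of $\Sigma(L)$ \cite{Greene}. We recall it in order to locate one of its handles. For each crossing $c$ of $D$, a small ball about $c$ lifts to a solid torus $T_c\subset\Sigma(L)$.

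\begin{proposition}\label{prop:greene}
For each $c$, the manifold $\Sigma(L)\smallsetminus\operatorname{int}T_c$ has a definite decomposition.
\end{proposition}

\begin{proof}
The projection sphere cuts the complement of the crossing balls into an upper and a lower ball. These lift to balls $E_0,E_1$ and $E_0',E_1'$ respectively. We can label them so that $E_i$ is glued to $E'_i$ along the white regions and to $E'_{1-i}$ along the black regions.

Then $E_0'\cup E_1\cup E_1'$ is a handlebody, and the faces of $E_1$ over the unmarked regions form a complete system of meridian discs. Its complement is $E_0$ with every $T_c$ attached along a square. This is also a handlebody, whose meridian discs are those of the $T_c$.

The four balls cut $\partial T_c$ into a $2\times2$ grid of squares, and the Heegaard surface contains the complement of the square belonging to $E_0$. The faces of $E_1$ meet this punctured torus in two horizontal and two vertical arcs, one for each corner at $c$. The meridian of $T_c$ has slope $\pm1$, so it meets each arc once. Thus the generators of this Heegaard diagram are the Kauffman states. Their signed count is $\pm|H_1(\Sigma(L);\bZ)|$, which in absolute value is their number. So they all have the same sign.

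Fix a generator, and let $z$ be its point on the meridian of $T_c$. Omit the 2-handle for $T_c$, and absorb the 1-handle through $z$ into the 0-handle to form $V$. This gives a decomposition of $\Sigma(L)\smallsetminus\operatorname{int}T_c$ in which $Z$ is a collar. Its states correspond to the generators containing $z$. Hence it has a state, and all of its states have the same sign.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Surgery on tunnel number one knots}
This class contains the $(1,1)$ knots, and with them the twisted torus knots of \cite{CW}.

\begin{theorem}\label{thm:tunnel}
Let $K$ be a knot of tunnel number one. Every weakly order-detected rational slope on its exterior is foliation-detected. If $K$ has a positive L-space surgery, then no rational slope $r>2g(K)-1$ is weakly order-detected, and the peripheral subgroup is cofinal in every left-ordering of the knot group.
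\end{theorem}

\begin{proof}
The exterior has a coherent decomposition by Proposition \ref{prop:genus2}. Apply Theorem \ref{thm:main} and its corollaries, together with (F3).
\end{proof}

\subsection{Almost alternating links and their knots}\label{sub:aa}
A link is \emph{almost alternating} if it has a diagram that becomes alternating after one crossing change. More generally, we allow one crossing of an alternating diagram to be replaced by any rational tangle.

\begin{theorem}\label{thm:aa}
Let $L'$ be obtained from a connected alternating diagram by replacing one crossing with a rational tangle. If $\Sigma(L')$ is irreducible and has left-orderable fundamental group, then it admits a co-oriented taut foliation.
\end{theorem}

\begin{proof}
Let $L$ be the alternating link and $c$ the crossing. Then $\Sigma(L')$ is a Dehn filling of $\Sigma(L)\smallsetminus\operatorname{int}T_c$, so it has a definite decomposition by Proposition \ref{prop:greene}. Apply Proposition \ref{prop:definite} and Theorem \ref{thm:main}.
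\end{proof}

If $L'$ has $k$ components, then $H_1(\Sigma(L');\bZ/2)$ has dimension $k-1$. These manifolds therefore have unbounded Heegaard genus.

When $L'$ is an almost alternating diagram of the unknot, the manifold $\Sigma(L)\smallsetminus\operatorname{int}T_c$ is the exterior of a knot $K$ in $\Sigma(L')=S^3$. We say that $K$ \emph{arises} from the diagram. Such knots have L-space surgeries \cite{MT}, and their geometry is studied in \cite{DMV}. For non-trivial $K$, a surgery can be the double branched cover of an alternating link only if $|r|\le4g(K)+3$ \cite{McCoy}. So \cite{BGW} reaches only a bounded part of the range below.

\begin{theorem}\label{thm:D}
Let $K$ be a non-trivial knot arising from an almost alternating diagram of the unknot, mirrored if necessary so as to have a positive L-space surgery. Then $\pi_1(S^3_r(K))$ is not left-orderable for any rational $r\ge2g(K)-1$. No rational slope $r>2g(K)-1$ is weakly order-detected.
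\end{theorem}

\begin{proof}
Let $r\ge2g(K)-1$, so that $S^3_r(K)$ is an L-space by (F3). If it is irreducible, its group is not left-orderable by Theorem \ref{thm:aa} and (F1). If it is reducible, it has a lens space summand \cite{GL}, and its group has torsion.

The knot group is left-orderable \cite{BRW}. By Propositions \ref{prop:definite} and \ref{prop:greene}, the exterior of $K$ has a coherent decomposition. The last claim now follows from Corollary \ref{cor:slopes}.
\end{proof}

\subsection{Surgery on alternating links}
Let $L=L_1\cup\dots\cup L_m$ be an oriented non-split alternating link, and write $\ell_i=\sum_{j\ne i}\operatorname{lk}(L_i,L_j)$. Let $Y$ be the result of surgery with coefficient $p_i/q_i$ on each $L_i$. There is a homomorphism $\pi_1(Y)\to\bZ/2$ that is non-trivial on every meridian exactly when each $p_i+q_i\ell_i$ is even.

\begin{theorem}\label{thm:links}
Suppose that either
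\begin{enumerate}
\item $Y$ is irreducible and $p_i+q_i\ell_i$ is even for every $i$, or
\item $L$ is hyperbolic and each $p_i/q_i$ lies outside a finite set depending only on $L$.
\end{enumerate}
If $\pi_1(Y)$ is left-orderable, then $Y$ admits a co-oriented taut foliation.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}, it is enough to show that the decomposition of Proposition \ref{prop:dehn} is coherent. It has a state, since a connected graph has a spanning tree.

In case (1), every loop with odd total linking number is non-trivial in $\pi_1(Y)$. So states of opposite sign are not homotopic. The core of $V$ is a meridian, and is therefore non-trivial. Each meridian is also homotopic to a power of the core of the corresponding surgery torus, so these cores are non-trivial as well.

For case (2), consider the core of $V$ and the loops of odd total linking number by which pairs of states differ. These give finitely many non-trivial conjugacy classes in the link group. By Thurston's hyperbolic Dehn surgery theorem \cite{Thurston}, after excluding finitely many slopes on each component, $Y$ is hyperbolic and the cores of the surgery tori are geodesics. Moreover, the holonomy representations converge to that of the complete structure as the slopes become long. After excluding finitely many more slopes, our finitely many classes are therefore non-trivial in $\pi_1(Y)$. Hence $Y$ is irreducible and the decomposition is coherent.
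\end{proof}

\end{document}
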